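\documentclass[reqno, 12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand \R {\mathbb{R}}
\newcommand \Ob {\mathcal{O}}
\newcommand \eps {\varepsilon}
\DeclareMathOperator \supp {supp}
\DeclareMathOperator \tr {tr}
\DeclareMathOperator \WF {WF}
\DeclareMathOperator \re {Re}
\DeclareMathOperator \im {Im}

\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\title{Resonances detect trapping for every planar obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth trapping obstacle in the plane has infinitely many Dirichlet resonances in a logarithmic neighborhood of the real axis. Thus a planar obstacle is nontrapping if and only if each such neighborhood contains only finitely many resonances. The trapped rays may be degenerate, and may touch the boundary to infinite order.
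\end{abstract}

\maketitle

\section{Introduction}

Let
\[
\Omega = \R^2 \setminus \Ob, \qquad R(\lambda) = (-\Delta_\Omega - \lambda^2)^{-1}, \quad \im \lambda > 0,
\]
where the obstacle $\Ob$ is the closure of a bounded open set with $C^\infty$ boundary, $\Omega$ is connected, and $\Delta_\Omega$ is the Dirichlet Laplacian. For $\chi \in C_0^\infty(\R^2)$ equal to $1$ near $\Ob$, the cutoff resolvent $\chi R(\lambda)\chi$ continues meromorphically across $(0,\infty)$, and its poles are the resonances. Fix a small $\theta>0$, let $\lambda_j$ be the resonances with $|\lambda_j| \ge 1$ and $-\theta < \arg \lambda_j < 0$, repeated according to multiplicity, and put
\[
N_M(r) = \#\{j;\ |\lambda_j| \le r,\ \im \lambda_j \ge -M \log |\lambda_j|\}.
\]
A \emph{ray} is the projection to $\overline\Omega$ of a generalized bicharacteristic of the wave equation in the sense of Melrose-Sj\"ostrand \cite{ms}, parametrized by time. The obstacle is \emph{trapping} if some ray $\R \to \overline \Omega$ is bounded.

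\begin{thm}
Suppose $\Ob \subset \R^2$ is trapping. Then periodic rays exist and have a least period $\ell>0$, and
\begin{equation}\label{e:main}
\limsup_{r \to \infty} \frac{N_M(r)}{r} > 0 \qquad \textrm{for every } M > 1/\ell.
\end{equation}
Moreover, $\ell$ is the first point of the singular support of $\re \sum_j e^{-i\lambda_j t}$ in $(0,\infty)$.
\end{thm}

If $\Ob$ is nontrapping, then propagation of singularities \cite{ms} and the method of Vainberg \cite{v} (see also \cite{tz}) show that every $N_M$ is bounded, and that
\begin{equation}\label{e:nontrap}
\|\chi R(\lambda)\chi\|_{L^2(\Omega) \to L^2(\Omega)} \le C/\lambda, \qquad \lambda \ge 1.
\end{equation}
The Theorem gives the converse in the plane:
\[
\Ob \textrm{ is nontrapping} \quad \Longleftrightarrow \quad N_M \textrm{ is bounded for every } M.
\]
In particular, the location of the poles alone implies \eqref{e:nontrap}. Results in the opposite direction, from a resolvent estimate at the real axis to a region without poles, hold in great generality: see Datchev \cite{d}. They are hard to reverse because the a priori bounds on the resolvent away from its poles are only exponential.

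The question of whether trapping must produce resonances near the real axis goes back to Lax-Phillips \cite{lp}, who conjectured that $\im\lambda_j \to 0$ along a subsequence. Ikawa \cite{i} showed that this fails for two strictly convex obstacles, and later conjectured that some strip contains infinitely many resonances (see \cite{cp} for the history). Petkov-Stoyanov \cite{ps} formulate a logarithmic version in odd dimensions. Positive results are known for two strictly convex obstacles (Bardos-Guillot-Ralston \cite{bgr}, Ikawa \cite{i}, G\'erard \cite{g}) and for several analytic ones satisfying a no-eclipse condition (Chaubet-Petkov \cite{cp}). For general shapes the closest result is that of Sj\"ostrand-Zworski \cite{sz}, stated for even dimensions in \cite[Theorem 2]{z}. It gives a linear lower bound on $N_M$ for every $M>0$, provided there is a nondegenerate, transversally reflected periodic ray whose period is shared by no other. Our Theorem needs no hypothesis other than trapping, but it requires $M>1/\ell$. It does not settle Ikawa's conjecture.

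We prove that the wave trace is singular at $\ell$. First we show that the shortest periodic rays run along segments perpendicular to the boundary at both ends, and that these minimize length from one side. The role of such segments in planar trapping goes back to Morawetz-Ralston-Strauss \cite{mrs}, and our argument is a form of Birkhoff's use of a geodesic as a barrier. Then we find test functions on which all these rays contribute with the same sign. For a use of positivity in place of nondegeneracy on closed manifolds, see Li-Wu-Zhou \cite{lwz}.

The main difficulty is that a shortest segment may touch the boundary between its ends, to any order, so that no parametrix is available. We compare its contribution with an alternating sum of four wave traces, of the kind studied by Hanisch-Strohmaier-Waters \cite{hsw} and Fang-Strohmaier \cite{fs}, and bound that sum from below with the Feynman-Kac formula.

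\section{Proof of Theorem}

We use the following standard properties of rays \cite[\S 24.3]{h}. A ray $\gamma$ has one-sided velocities of unit length. At a boundary point they are related by the law of reflection, and so coincide if they are tangent. If $\nu$ is the unit normal pointing into $\Omega$, then
\begin{equation}\label{e:force}
\ddot \gamma = \nu(\gamma)\, m,
\end{equation}
where $m \ge 0$ is a measure supported in $\gamma^{-1}(\partial\Omega)$. Finally, a sequence of rays starting in a compact set has a subsequence converging to a ray.

It follows that \emph{a ray tangent to an open segment contained in $\overline\Omega$ runs along the whole segment}. Indeed, suppose the segment lies in $\{y=0\}$ and the obstacle touches it from below. By \eqref{e:force} the height $y(t)$ of the ray is locally convex, hence nonnegative. Where it is positive the ray is straight, so the ray could leave the segment only by a jump of its velocity at a point of tangency.

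A \emph{double normal} is a segment $[p,q] \subset \overline\Omega$ with $p,q \in \partial\Omega$ and $\nu(p) = -\nu(q) = (q-p)/|q-p|$. Traversed back and forth, it is a periodic ray. A \emph{neck} is a double normal of least length. It is \emph{grazing} if it meets $\partial\Omega$ between its ends.

\begin{lem}\label{l:geo}
A trapping obstacle has a neck. If necks have length $d$, then the least period of a ray is $\ell = 2d$, and the rays of period $\ell$ are the necks. Each neck is $[0,d]\times\{0\}$ in orthonormal coordinates $(x,y)$ such that, near the neck,
\begin{equation}\label{e:form}
\Ob = \{x \le a(y)\} \cup \{x \ge b(y)\} \cup \{y \le g(x)\}
\end{equation}
and
\begin{equation}\label{e:min}
|(a(u),u) - (b(v),v)| \ge d \qquad \textrm{for small } u,v \ge 0.
\end{equation}
Here $a,b,g$ are smooth, $a(y) = O(y^2)$, $b(y) = d + O(y^2)$, $g \le 0$, and $g^{-1}(0)$ is a compact subset of $(0,d)$, empty unless the neck is grazing.
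\end{lem}

The Hessian of the left side of \eqref{e:min} is
\[
Q(u,v) = (u-v)^2/d - a''(0)u^2 + b''(0)v^2 .
\]
Since $Q(u,v) \ge Q(|u|,|v|)$, and the mixed term is nonzero, we have
\begin{equation}\label{e:q}
Q \ge 0, \qquad 1/d - a''(0) > 0, \qquad 1/d + b''(0) > 0.
\end{equation}
Let $c$ be a grazing neck. A neck near $c$ joins $(a(u),u)$ to $(b(v),v)$, where $v = (1 - d\,a''(0))u + O(u^2)$. We call $u$ its \emph{height}. A neck cannot pass below a point where $g=0$, so $u \ge 0$, and if $u>0$ it is not grazing. The grazing necks form a compact set, so there are finitely many of them.

Next, place the obstacle in a large flat torus, let $X$ be the closure of its complement, and put
\[
U(t) = e^{-it\sqrt{-\Delta_X}}, \qquad w(t) = \re \tr U(t).
\]
By finite speed of propagation, on $(0,2\ell)$ the distribution $2w$ differs from the relative wave trace of $\Omega$ by a smooth function. Zworski's Poisson formula \cite[Theorem 1]{z} and Vodev's bound \cite{vo} therefore give
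\begin{equation}\label{e:poisson}
w - \re \sum_j e^{-i\lambda_j t} \in C^\infty((0,2\ell)), \qquad \#\{j;\ |\lambda_j| \le r\} \le Cr^2.
\end{equation}

Take $k \in C^\infty(\R;[0,\infty))$ with $k(t) = e^{-t}$ for $t \ge -1$ and $k(t) = 0$ for $t \le -2$, and put
\[
f(t) = \pi^{-1/2}\int_0^\infty k(t+s)s^{-1/2}ds, \qquad f_\sigma(t) = f(\sigma(t-\ell)).
\]
Then $f(t) = e^{-t}$ for $t \ge -1$, $f$ is a symbol of order $-1/2$, and
\begin{equation}\label{e:fhat}
\int e^{-i\lambda t} f_\sigma(t)dt = e^{i\pi/4} e^{-i\lambda \ell} (\sigma\lambda)^{-1/2}\, \hat k(\lambda/\sigma), \qquad \lambda > 0.
\end{equation}
For a distribution $v$ put
\[
J_\sigma(v) = \re \langle \phi v, f_\sigma \rangle,
\]
where $\phi \in C_0^\infty((0,2\ell);\R)$ is $1$ near $\ell$. If $v$ is smooth near $\ell$, then $J_\sigma(v) = O(\sigma^{-1/2})$ as $\sigma \to \infty$. In particular, up to such errors, the choice of $\phi$ does not matter. We will show that
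\begin{equation}\label{e:key}
w \in C^\infty((0,\ell)), \qquad \liminf_{\sigma \to \infty} J_\sigma(w) > 0,
\end{equation}
and that this implies \eqref{e:main}. The last assertion of the Theorem follows from \eqref{e:poisson} and \eqref{e:key}.

We deduce \eqref{e:key} from two further lemmas. The first moves the trace away from the boundary and localizes it. Given $t_0 \in (0,\ell]$, an integer $n \ge 1$, and $\psi \in C^\infty(X;[0,1])$ equal to $1$ near $\partial X$, put
\[
s = t_0/n, \qquad B = U(s)\psi, \qquad W(t) = \sum_{j=0}^{n-1} B^j U(t-js).
\]
We write $\equiv$ for equality modulo functions smooth near $t_0$. Below, $A$ is a classical pseudodifferential operator of order zero whose kernel has compact support in the interior, and $\WF'(A)$ is regarded as a set of points and unit directions.

\begin{lem}\label{l:loc}
\textup{(a)} If $\supp\psi$ is close enough to $\partial X$ and $n$ is large enough, then $\tr U \equiv \tr W(1-\psi)$.

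\textup{(b)} If no ray of period $t_0$ passes through $\WF'(A)$, then $\tr WA \equiv 0$.

Now let $t_0 = \ell$, let $z_0 \in \Omega$ lie on a neck $c$, and let $\xi_0$ be parallel to $c$. Suppose the kernel of $A$ is supported sufficiently near $(z_0,z_0)$ and $\WF'(A)$ is sufficiently near $(z_0,\xi_0)$.

\textup{(c)} Modulo functions smooth near $\ell$, $\tr WA$ depends only on $A$, $n$, and the restrictions of $\Ob$ and $\psi$ to a neighborhood of $c$ fixed in advance.

\textup{(d)} If $c$ is not grazing and the principal symbol of $A$ is nonnegative, then
\begin{equation}\label{e:pos}
J_\sigma(\tr WA) = \sigma^{1/2} \int \alpha(z)\, k\big(\sigma(L(z) - \ell)\big)dz + o(1).
\end{equation}
Here $L(z)$ is the length of the twice reflected ray from $z$ to $z$ with initial direction near $\xi_0$. The smooth function $\alpha$ is the principal symbol of $A$ at the start of this loop, times a positive factor depending only on $n$ and on the germs of $\Ob$ and $\psi$ along the loop.
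\end{lem}

The second provides a reference obstacle for each grazing neck.

\begin{lem}\label{l:model}
Let $c$ be a grazing neck. For every sufficiently small $\delta>0$ there is an obstacle $\Ob^c$ with the following properties.

\textup{(a)} Its necks are the necks of $\Ob$ near $c$ with height at most $\delta$. They meet $\partial \Ob^c$ and $\partial \Ob$ at the same points, and $\Ob^c$ agrees with $\Ob$ near those of height less than $\delta$. A twice reflected loop of $\Ob^c$ close to a neck has length $\ell$ only if it runs along a neck.

\textup{(b)} Its wave trace $w^c$ satisfies $\liminf_{\sigma \to \infty} J_\sigma(w^c) > 0$.
\end{lem}

\begin{proof}[Proof that \eqref{e:key} $\Longrightarrow$ \eqref{e:main}]
Take $\ell' \in (1/M,\ell)$ and $\supp\phi \subset (\ell',2\ell)$. For real $\lambda$ we have
\[
|\hat\phi(\lambda + \lambda_j)| \le C e^{\ell' \im\lambda_j}(1+|\lambda+\lambda_j|)^{-4}.
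\]
Hence \eqref{e:poisson} gives
\[
\int_{-r}^r |\widehat{\phi w}(\lambda)|d\lambda \le C + C N_M(2r) + C\sum_{|\lambda_j| \le 2r} |\lambda_j|^{-M\ell'} \le C N_M(2r) + o(r).
\]
If \eqref{e:main} fails, this is $o(r)$. Then \eqref{e:fhat} and a dyadic decomposition in $\lambda$ give
\[
|J_\sigma(w)| \le C\sigma^{-1/2}\int |\widehat{\phi w}(\lambda)|\, |\lambda|^{-1/2}\, |\hat k(\lambda/\sigma)|\,d\lambda = o(1),
\]
contradicting \eqref{e:key}.
\end{proof}

\begin{proof}[Proof that Lemmas \ref{l:geo}, \ref{l:loc} and \ref{l:model} $\Longrightarrow$ \eqref{e:key}]
Smoothness on $(0,\ell)$ follows from Lemma \ref{l:loc}(a),(b). Now take $t_0 = \ell$.

For each grazing neck $c$ choose $\delta$ in Lemma \ref{l:model} as follows. If the heights of the necks near $c$ fill an interval $[0,\eps]$, we say that $c$ \emph{bounds a band}, and we take $\delta$ much smaller than $\eps$. Otherwise we take a small $\delta$ which is not the height of a neck. Let $K^c$ be the set of points and directions along the necks of $\Ob^c$. For small $\delta$ these sets are closed and disjoint.

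Choose $n$, $\psi$ and $\psi^c$ so that Lemma \ref{l:loc}(a) holds for $\Ob$ and for each $\Ob^c$. By Lemma \ref{l:model}(a), once $\supp\psi$ is close enough to $\partial\Ob$ we may take $\psi^c = \psi$ near the necks of $\Ob^c$. A microlocal partition of unity and Lemma \ref{l:loc}(b) give
\[
\tr U \equiv \sum_{i \in I} \tr WA_i, \qquad \tr U^c \equiv \sum_{i \in I^c} \tr W^cA_i .
\]
Here $I$ is finite, the $A_i$ have nonnegative principal symbols, and each is localized as closely as we wish to a point and direction along a neck. The set $I^c$ consists of the indices for which this center lies in $K^c$, and $\WF'(A_i) \cap K^c = \varnothing$ for $i \notin I^c$. Let $I^0$ be the set of indices belonging to no $I^c$. Then
\begin{equation}\label{e:sum}\begin{split}
J_\sigma(w) = {}&\sum_c J_\sigma(w^c) + \sum_{i \in I^0} J_\sigma(\tr WA_i) \\
&+ \sum_c\sum_{i \in I^c} J_\sigma(\tr WA_i - \tr W^cA_i) + o(1).
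\end{split}\end{equation}
By \eqref{e:pos}, each term of the second sum has nonnegative lower limit.

Suppose first that no neck is grazing, so that only the second sum is present. For some $i$ the function $\alpha$ is positive at a point of a neck. Along that neck $L = \ell$ and $\nabla L = 0$, because $\nabla L$ is the difference of the final and initial directions of the loop. So $|L - \ell| \le Cy^2$, and \eqref{e:pos} has positive lower limit.

Suppose next that there are grazing necks but none bounds a band. Then the third sum is $o(1)$ by Lemma \ref{l:loc}(c), and the first has positive lower limit by Lemma \ref{l:model}(b).

Suppose finally that some grazing neck bounds a band. By dominated convergence, \eqref{e:pos} implies
\[
\sigma^{-1/2}J_\sigma(\tr WA) \longrightarrow \int_{\{L = \ell\}} \alpha(z)dz.
\]
The necks of the band with height greater than $2\delta$ cover a set of positive area, so the second sum is at least $\sigma^{1/2}/C$. In the third sum, Lemma \ref{l:loc}(c) disposes of all terms except those centered on a neck of height exactly $\delta$. For these, \eqref{e:pos} applies to both obstacles. By Lemma \ref{l:model}(a), $\{L^c = \ell\} \subset \{L = \ell\}$, and $\alpha^c = \alpha$ almost everywhere on the smaller set. So the third sum is at least $-o(\sigma^{1/2})$, and $J_\sigma(w) \to \infty$.
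\end{proof}

\begin{proof}[Proof of Lemma \ref{l:geo}]
Let $\gamma$ be a bounded ray. We will find a double normal. When $\gamma$ has period $T$, we will show that either there is one of length less than $T/2$, or else $\gamma$ runs along one of length $T/2$ satisfying \eqref{e:form} and \eqref{e:min}. This suffices, because the double normals form a compact set and their lengths are bounded away from zero.

If $\Ob$ is disconnected, let $d_1$ be the least distance between two components. A segment realizing it is a double normal which meets $\Ob$ only at its ends and satisfies \eqref{e:min}. If $\gamma$ has period $T$ and meets two components, then $T \ge 2d_1$, with equality only if $\gamma$ runs along such a segment. If $\gamma$ meets only one component, it is a ray for that component alone. A double normal of that component either is one for $\Ob$, or meets another component and is longer than $d_1$. So we may assume that $\Ob$ is connected.

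Let $Z$ be the closure of $\gamma(\R)$. It is compact and connected, and through each of its points passes a ray contained in $Z$. Let $H$ be the convex hull of $\Ob$. A ray through a point outside $H$ is unbounded. So is a ray through a point of $\partial H$, since it either runs along a supporting line or passes outside $H$. Hence $Z$ lies in the interior of $H$, and in a single pocket $D$ of $\Ob$. This is a closed Jordan domain bounded by a segment of $\partial H$, which we call the lid, and an arc $\beta\colon[0,S] \to \partial\Ob$. The two meet in cusps at $\beta(0)$ and $\beta(S)$.

Let $[s_-,s_+] \subset (0,S)$ be the smallest interval containing $\beta^{-1}(Z)$. We have $s_-<s_+$, since a bounded ray meets the boundary at more than one point. Let $c$ be any shortest path in $D$ from $\beta([0,s_-])$ to $\beta([s_+,S])$, with ends $\beta(s_0)$ and $\beta(s_1)$. We claim that $c$ is a double normal.

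By minimality, $c$ is simple and meets these two arcs only at its ends. Points of $D$ at distance $\eps$ from the cusp $\beta(0)$ are within $o(\eps)$ of $\beta([0,s_-])$, so $s_0>0$, and similarly $s_1<S$. Also $c$ does not meet the lid, since it would then run along the lid to a cusp. Let $G$ be the component of $D \setminus c$ containing the lid. It is bounded by the Jordan curve made up of the lid, $\beta([0,s_0])$, $c$, and $\beta([s_1,S])$. We have
\begin{equation}\label{e:barrier}
Z \cap G = \varnothing.
\end{equation}
Indeed, $Z \cap G$ contains no point of $\partial \Ob$. So a ray in $Z$ meeting $G$ would cross it along a straight segment with both ends on $c$, and this segment would shorten $c$.

The path $c$ is straight except possibly at points $z = \beta(s)$ with $s_-<s<s_+$. Join such a point of $c$ to the lid by an arc in $G$. This arc separates $\beta(s_-)$ from $\beta(s_+)$ in $D$, so it meets $Z$, and \eqref{e:barrier} forces $z \in Z$. Take coordinates centered at $z$ with $\nu(z) = (0,1)$. Being locally shortest, $c$ is near $z$ the graph of a concave function $\kappa$ with $\kappa(0) = \kappa'(0) = 0$, and $G$ lies above this graph. By \eqref{e:barrier}, a ray in $Z$ through $z$ satisfies $y(t) \le \kappa(x(t)) \le 0$. By \eqref{e:force}, $y(t)$ is convex, so it vanishes identically near $z$, and then so does $\kappa$. Thus $c$ is a segment, and between its ends the obstacle can touch it only from the side opposite to $G$.

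Let $\vartheta \in [0,\pi]$ be the angle between $c$ and $\beta'(s_0)$. If $\vartheta>\pi/2$ we can shorten $c$ by decreasing $s_0$. If $\vartheta<\pi/2$ and $s_0<s_-$ we can shorten it by increasing $s_0$. If $\vartheta<\pi/2$ and $s_0 = s_-$, take a ray in $Z$ through $\beta(s_0)$. By the law of reflection, one of its two branches leaves this point at an angle at least $\pi/2$ with $\beta'(s_0)$. That branch enters $G$, contradicting \eqref{e:barrier}. So $\vartheta = \pi/2$. The same holds at the other end, and the claim is proved.

Choosing the $y$-axis to point into $G$ gives \eqref{e:form}. The segments in \eqref{e:min} are competitors in the definition of $c$, so \eqref{e:min} holds. Finally, if $\gamma$ has period $T$, then one period consists of two paths between $\beta(s_-)$ and $\beta(s_+)$, and both are competitors. So $c$ has length at most $T/2$. If equality holds, both paths are minimizers, and what we have proved about $c$ applies to each of them.
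\end{proof}

\begin{proof}[Proof of Lemma \ref{l:loc}]
We use the theorem of Melrose-Sj\"ostrand \cite{ms}, \cite[Theorem 24.5.3]{h}: the boundary wavefront set of a solution of the Dirichlet wave equation is a union of maximally extended generalized bicharacteristics.

For $\varphi \in L^2(X)$, the solution $U(t)\varphi$ is obtained from $\cos(t\sqrt{-\Delta_X})\varphi$ by a pseudolocal multiplier in $t$. So at $t=0$ its singularities lie over $\supp \varphi$, and in the interior they are given by $\WF(\varphi)$. Since $1-\psi$ is supported in the interior, replacing $\varphi$ by $\psi\varphi = \varphi - (1-\psi)\varphi$ creates no new singularities. Consequently a product of factors $\psi$ and $U(t_i)$, with all $t_i \ge 0$, moves singularities along rays of length $\sum t_i$ which lie over $\supp\psi$ whenever a factor $\psi$ is applied. We take $|t-t_0|<s/2$, so that this covers all the products below.

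We also use the following consequence of the closed graph theorem. If a strongly continuous family $F(t)$ of operators on $L^2(X)$ is such that $F(t)\varphi(z)$ is smooth in $(t,z)$ for every $\varphi$, then $F(t)$ is a smooth family of trace class operators.

(a) Inserting $1 = (1-\psi)+\psi$ repeatedly, we obtain
\[
U(t) = \sum_{j=0}^{n-1} U(t-js)(1-\psi)B^j + F(t), \qquad F(t) = U(t-(n-1)s)\psi B^{n-1}.
\]
By cyclicity, the trace of the sum is $\tr W(t)(1-\psi)$. The rays along which $F(t)$ moves singularities stay within $2s$ of $\supp \psi$. If $\supp\psi$ is close enough to $\partial X$ and $n$ is large enough, the distance between the ends of such a ray is bounded away from zero. Otherwise a limit would give a ray of length $t_0$ contained in $\partial X$ with equal ends. It would go around a whole boundary component, which \eqref{e:force} forbids because each component has a strictly convex arc. Thus $\tr F(t)\chi_1 = \tr \chi_2F(t)\chi_1$ is smooth whenever $\chi_1,\chi_2$ are cutoffs with small support and $\chi_2\chi_1 = \chi_1$. A partition of unity gives $\tr F \equiv 0$.

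(b) We may assume that $\WF'(A)$ is small. Take $A'$ with slightly larger microsupport such that $A(1-A')$ is smoothing. Then $\tr WA \equiv \tr A'WA$. By compactness, no ray of length near $t_0$ goes from $\WF'(A)$ to $\WF'(A')$, so $\tr A'WA \equiv 0$.

(c) The only ray through $(z_0,\xi_0)$ is the one running along $c$. By compactness, rays of length at most $2\ell$ starting in $\WF'(A)$ stay in a compact subset of the neighborhood $V$ in which two given obstacles and cutoffs agree. In $V$, the difference of the two solutions with initial value $A\varphi$ solves the Dirichlet wave equation and has no singularities at $t=0$. Its singularities are among those of the two solutions, so they stay in that compact subset. Following one backwards would lead to a singularity at $t=0$, so there are none. The same holds after each factor $\psi$. Hence the two operators $A'WA$ differ by a smooth family of trace class operators.

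(d) The rays in question have two transversal reflections. We first check that $z_0$ has no conjugate point along the periodic ray at any time in $(0,\ell]$. For a periodic transversal displacement $y(t)$, with values $u$ and $v$ at the two reflections, the second variation of length is
\[
\int_0^\ell \dot y^2dt - 2a''(0)u^2 + 2b''(0)v^2 \ge 2Q(u,v) \ge 0,
\]
by \eqref{e:q}. The first inequality is strict unless $y$ is linear between reflections. A Jacobi field from $z_0$ to its first conjugate point, extended by zero, would have second variation zero. But it has one sign and vanishes at $z_0$ without vanishing nearby, so it is not linear between reflections.

Geometric optics for transversal reflections \cite{gm} now shows that, microlocally near this ray and for $t$ near $\ell$, the kernel of $U(t)$ is
\[
e^{-i\pi/4}\int_0^\infty e^{i\lambda(L(z,z') - t)}\lambda^{1/2}\, e(z,z',\lambda)d\lambda.
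\]
Here $L(z,z')$ is the length of the twice reflected ray from $z'$ to $z$, and $e$ is a classical symbol of order zero which vanishes for small $\lambda$. Its principal part is positive. Indeed, before the first reflection the kernel has the same form with principal part $(2\pi)^{-3/2}|z-z'|^{-1/2}$. The transport equation preserves the sign in the absence of conjugate points, and each of the two reflections contributes a factor $-1$.

By Egorov's theorem applied to $1-\psi$, the operator $W(t)$ is microlocally $U(t)$ composed with a pseudodifferential operator. The principal symbol of this operator is $1$ plus a sum of products of values of $\psi$ along the ray, and so is positive. Therefore
\[
\tr W(t)A \equiv \frac{e^{-i\pi/4}}{\pi}\int_0^\infty\!\!\int e^{i\lambda(L(z)-t)}\lambda^{1/2}\, \tilde\alpha(z,\lambda)\,dz\,d\lambda,
\]
where $\tilde\alpha$ is a symbol, compactly supported in $z$, with $\tilde\alpha = \alpha + O((1+\lambda)^{-1})$. By \eqref{e:fhat},
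\[
J_\sigma(\tr WA) = \frac{\sigma^{-1/2}}{\pi}\int \alpha(z) \re\int_0^\infty e^{i\lambda(L(z)-\ell)}\hat k(\lambda/\sigma)\,d\lambda\,dz + O(\sigma^{-1/2}\log\sigma).
\]
Since $k$ is real, Fourier inversion gives \eqref{e:pos}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:model}]
We use the coordinates of \eqref{e:form}, extending $g$ to $\R$ without new zeros so that it is constant for large $|x|$. Fix a small $\eta>0$, and let $\delta$ be much smaller than $\eta$. Take a nondecreasing $\zeta \in C^\infty(\R)$ with $\zeta(r) = r$ for $r \ge -1$ and $\zeta(r) = -2$ for $r \le -3$, and put $g_\eta = \eta\,\zeta(g/\eta)$. Since $g \le 0$ we have $|g'| \le C|g|^{1/2}$, and hence $|g_\eta'| \le C\eta^{1/2}$.

Let $\Ob_0$ be the slab
\[
\{-2 \le x \le d+2,\ -1 \le y \le g_\eta(x)\}.
\]
Let $\Ob_1$ and $\Ob_2$ be obtained by adding to it, respectively, the blocks
\[
\{-1 \le x \le a(y),\ -2\eta \le y \le 2\delta\}, \qquad \{b(y) \le x \le d+1,\ -2\eta \le y \le \eta\}.
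\]
We smooth each corner within distance $\eta^3$, keeping the normal between its directions on the two adjacent sides up to $O(\eta)$, and only removing material at convex corners. We smooth the upper right corner of the first block so that the boundary follows $x = a(y)$ up to $y=\delta$ and lies in $\{x<a(y)\}$ for $y>\delta$. Put
\[
\Ob^c = \Ob_3 = \Ob_1 \cup \Ob_2, \qquad T_j = \overline{\Ob_j \setminus \Ob_0}, \quad j=1,2.
\]

(a) A double normal cannot end on the boundary of the convex hull. At all other boundary points of these four obstacles, the vertical component of $\nu$ is at least $-C\eta$. So a double normal must be nearly horizontal, with $\nu$ near $(1,0)$ at its left end and near $(-1,0)$ at its right end. The first condition can hold only for $x$ near $0$, $d+1$ or $d+2$, and the second only for $x$ near $-2$, $-1$ or $d$. Thus $\Ob_0$, $\Ob_1$, $\Ob_2$ have no double normals, and those of $\Ob_3$ join $T_1$ to $T_2$.

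We claim that
\begin{equation}\label{e:dist}
\textrm{every path from $T_1$ to $T_2$ avoiding the interior of $\Ob_0$ has length at least $d$.}
\end{equation}
Fix $x_0$ with $g(x_0) = 0$. Such a path of length at most $d$ passes through a point $z = (x_0,y_0)$ with $0 \le y_0 \le C\eta$. By \eqref{e:q} we have $1/x_0 - a''(0)>0$, so the function $u \mapsto |(a(u),u) - z|$ is uniformly convex near $0$. Its derivative at $0$ is nonpositive, so its minimum is attained at a small $u \ge 0$. Its value at $-2\eta$ exceeds the minimum by at least $\eta^2/C$, which is more than the smoothing of the lower corner can save. Hence every point of $T_1$ other than $(a(u),u)$ is farther from $z$ than $(a(u),u)$ is. The same holds for $T_2$ and a point $(b(v),v)$ with $v \ge 0$ small. Now \eqref{e:dist} follows from \eqref{e:min}.

In case of equality, the path is the segment from $(a(u),u)$ to $(b(v),v)$, and $u \le \delta$. If it is not $c$, it misses $\Ob_0$, so minimality makes it perpendicular to the boundary at both ends. Then $v = O(\delta)$, and it is a neck of $\Ob$. Conversely, necks of $\Ob$ of height at most $\delta$ are double normals of $\Ob_3$. This proves (a).

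(b) Let $X_j$ and $w_j$ be the domain and wave trace associated to $\Ob_j$, in a torus with sides parallel to the axes. Put
\[
v = w_3 - w_1 - w_2 + w_0.
\]
By Lemma \ref{l:geo} the obstacles $\Ob_0$, $\Ob_1$, $\Ob_2$ are nontrapping. So Lemma \ref{l:loc}(a),(b) shows that $w^c - v$ is smooth near $\ell$.

We first show that $v = 0$ on $(-\ell,\ell)$, by a finite speed of propagation argument as in \cite{fs}. Let $\varphi \in L^2(X_0)$ have small support, and let $u_j = \cos(t\sqrt{-\Delta_{X_j}})(\varphi|_{X_j})$, extended by zero. For $j=1,2$, the difference $u_0 - u_j$ is supported at points which can be reached from $\supp\varphi$ by a path in $X_0$ of length at most $|t|$ meeting $T_j$. The function $u_3 - u_1 - u_2 + u_0$ equals $u_0-u_2$ on $T_1$ and $u_0-u_1$ on $T_2$, and it vanishes on $\partial\Ob_0$. In $X_3$ it solves the wave equation with zero Cauchy data. So it is supported at points which can be reached by such a path meeting both $T_1$ and $T_2$. By \eqref{e:dist} a closed path meeting both has length at least $\ell$, and a partition of unity gives the assertion.

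Since $v$ is tempered and $f_\sigma(t) = e^{-\sigma(t-\ell)}$ near $[\ell,\infty)$, it follows that
\begin{equation}\label{e:laplace}
J_\sigma(w^c) = e^{\sigma\ell}\int_0^\infty e^{-\sigma t}v(t)dt + o(1) = \sigma e^{\sigma\ell}\int_0^\infty e^{-\sigma^2\tau}\Theta(\tau)d\tau + o(1),
\end{equation}
where
\[
\Theta(\tau) = \int_\R \frac{e^{-t^2/4\tau}}{\sqrt{4\pi\tau}}\,v(t)dt = \tr e^{\tau\Delta_{X_3}} - \tr e^{\tau\Delta_{X_1}} - \tr e^{\tau\Delta_{X_2}} + \tr e^{\tau\Delta_{X_0}}.
\]
For the second equality in \eqref{e:laplace} we used the evenness of $v$ and the identity
\begin{equation}\label{e:sub}
e^{-\sigma|t|} = 2\sigma\int_0^\infty e^{-\sigma^2\tau}\,\frac{e^{-t^2/4\tau}}{\sqrt{4\pi\tau}}\,d\tau.
\end{equation}

By the Feynman-Kac formula, $\tr e^{\tau\Delta_{X_j}}$ is the Wiener measure, integrated over the base point, of the loops of duration $\tau$ which avoid $\Ob_j$. By inclusion-exclusion, $\Theta(\tau)$ is the measure of the loops which avoid $\Ob_0$ and meet both $T_1$ and $T_2$. In particular $\Theta \ge 0$.

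For small $\tau$, these include every loop whose $y$-coordinate stays in $(0,\sqrt\tau)$ and whose $x$-coordinate takes both values $-C\tau$ and $d+C\tau$, for a suitable $C$. The measure is a product of measures for the two coordinates. The condition on $y$ has measure $\sum_{j \ge 1}e^{-\pi^2j^2}$. For the condition on $x$, recall that the Dirichlet heat trace of an interval of length $r$ is
\[
\frac{r}{\sqrt{4\pi\tau}}\sum_{j \in \mathbb Z}e^{-j^2r^2/\tau} - \frac12.
\]
Inclusion-exclusion on a long circle then shows that this condition has measure
\[
(1+o(1))\,\frac{r}{\sqrt{\pi\tau}}\,e^{-r^2/\tau}, \qquad r = d+2C\tau.
\]
Since $\ell = 2d$, we conclude that $\Theta(\tau) \ge \tau^{-1/2}e^{-\ell^2/4\tau}/C$ for small $\tau$. Inserting this into \eqref{e:laplace}, and using \eqref{e:sub} with $t=\ell$, we obtain $\liminf_{\sigma \to \infty} J_\sigma(w^c)>0$.
\end{proof}

\begin{thebibliography}{HSW}

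\bibitem[BGR]{bgr} C. Bardos, J.-C. Guillot and J. Ralston, La relation de Poisson pour l'\'equation des ondes dans un ouvert non born\'e. Application \`a la th\'eorie de la diffusion, \emph{Comm. Partial Differential Equations} 7 (1982), 905--958.

\bibitem[CP]{cp} Y. Chaubet and V. Petkov, Dynamical zeta functions for billiards, arXiv:2201.00683.

\bibitem[Da]{d} K. Datchev, Extending cutoff resolvent estimates via propagation of singularities, \emph{Comm. Partial Differential Equations} 37 (2012), 1456--1461.

\bibitem[FS]{fs} Y.-L. Fang and A. Strohmaier, Trace singularities in obstacle scattering and the Poisson relation for the relative trace, arXiv:2104.01017.

\bibitem[G\'e]{g} C. G\'erard, Asymptotique des p\^oles de la matrice de scattering pour deux obstacles strictement convexes, \emph{M\'em. Soc. Math. France} 31 (1988).

\bibitem[GM]{gm} V. Guillemin and R. Melrose, The Poisson summation formula for manifolds with boundary, \emph{Adv. Math.} 32 (1979), 204--232.

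\bibitem[HSW]{hsw} F. Hanisch, A. Strohmaier and A. Waters, A relative trace formula for obstacle scattering, arXiv:2002.07291.

\bibitem[H\"o]{h} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem[Ik]{i} M. Ikawa, On the poles of the scattering matrix for two strictly convex obstacles, \emph{J. Math. Kyoto Univ.} 23 (1983), 127--194.

\bibitem[LP]{lp} P. Lax and R. Phillips, \emph{Scattering Theory}, Academic Press, 1967.

\bibitem[LWZ]{lwz} Y. Li, Y. Wu and J. Zhou, Shortest closed geodesics on three-dimensional isospectral manifolds, arXiv:2609.28380.

\bibitem[MS]{ms} R. Melrose and J. Sj\"ostrand, Singularities of boundary value problems I, II, \emph{Comm. Pure Appl. Math.} 31 (1978), 593--617, and 35 (1982), 129--168.

\bibitem[MRS]{mrs} C. Morawetz, J. Ralston and W. Strauss, Decay of solutions of the wave equation outside nontrapping obstacles, \emph{Comm. Pure Appl. Math.} 30 (1977), 447--508.

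\bibitem[PS]{ps} V. Petkov and L. Stoyanov, Singularities of the scattering kernel related to trapping rays, arXiv:0906.2465.

\bibitem[SZ]{sz} J. Sj\"ostrand and M. Zworski, Lower bounds on the number of scattering poles, \emph{Comm. Partial Differential Equations} 18 (1993), 847--857.

\bibitem[TZ]{tz} S.-H. Tang and M. Zworski, Resonance expansions of scattered waves, \emph{Comm. Pure Appl. Math.} 53 (2000), 1305--1334.

\bibitem[Va]{v} B. Vainberg, \emph{Asymptotic Methods in Equations of Mathematical Physics}, Gordon and Breach, 1989.

\bibitem[Vo]{vo} G. Vodev, Sharp bounds on the number of scattering poles in the two dimensional case, \emph{Math. Nachr.} 170 (1994), 287--297.

\bibitem[Zw]{z} M. Zworski, Poisson formula for resonances in even dimensions, \emph{Asian J. Math.} 2 (1998), 609--618.

\end{thebibliography}

\end{document}
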